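\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\la}{\lambda}
\newcommand{\ext}[1]{\textstyle\bigwedge^{#1}}

\begin{document}
\title[The arithmeticity problem]
{The Arithmeticity Problem for Hecke Algebra Representations of Braid Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D^\la$ be a simple module for the Hecke algebra of the braid group $B_n$
at a root of unity of order $\ell\ge5$, $\ell\ne6$. We prove that the image of
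$B_n$ in $\GL(D^\la)$ is an arithmetic group whenever $n\ge\ell(n-\la_1)+6$.
This extends Venkataramana's theorem on the Burau representation to a range
that includes Jones representations of dimension exponential in $n$. We also
show that the generic Hecke algebra representations with $\la_1>3n/4$ are
unfaithful.
\end{abstract}
\maketitle

\section{Introduction}

Suppose the braid group $B_n$ acts irreducibly by matrices whose entries are
cyclotomic integers. There are two things to find out about the image.
\begin{enumerate}
\item What is its Zariski closure?
\item Does it have finite index in the group of integral points of that closure?
\end{enumerate}
The image is called \emph{arithmetic} if the answer to (2) is yes, and
\emph{thin} otherwise. An answer to (1) cannot tell a lattice from a free
subgroup of it. A positive answer to (2) determines the image itself, up to
finite index.

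Much is known about the first question. Following work of Jones \cite{J1},
Freedman, Larsen and Wang \cite{FLW} found the closures of the unitary Hecke
algebra representations, using the fact that a braid generator has only two
eigenvalues. Larsen, Rowell and Wang \cite{LRW} developed the method for $N$
eigenvalues and applied it to BMW algebras. Images over finite fields have
been computed too, for Hecke algebras in \cite{BMM} and for the
$\mathrm{SO}(3)$ representations of mapping class groups in \cite{DGS}. None of
this decides the second question.

What is known about the second question mostly concerns the Burau
representation. A'Campo \cite{AC} proved arithmeticity at $-1$. For a few small
$n$ and special roots of unity, the image is a complex hyperbolic lattice
\cite{DM,Mc}, and Deroin and March\'e \cite{DeM} obtained such lattices from the
Fibonacci representations of five small surfaces. For $n=3$ the image is a
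triangle group, and it is thin for all but finitely many roots of unity
\cite{Mc}. The main general result is due to Venkataramana \cite{V3}: at a root
of unity of order $\ell\ge3$, the Burau image is arithmetic if $n\ge2\ell+1$.
We know of no corresponding theorem for the other Hecke algebra representations
with infinite image, apart from the exterior powers of the Burau representation.

This paper proves one. Fix a root of unity $\zeta$ of order $\ell\ge5$,
$\ell\ne6$, and put $K=\Q(\zeta)$ and $\O=\Z[\zeta]$. The \emph{Hecke algebra}
$H_n$ is the quotient of $KB_n$ by the relations
$$(\sigma_i-1)(\sigma_i+\zeta)=0.$$
Its simple modules $D^\la$ are indexed by the $\ell$-regular partitions $\la$
of $n$, and $D^{(n)}$ is the trivial module. The \emph{depth} of $D^\la$ is
$n-\la_1$. The only module of depth one is $R_n=D^{(n-1,1)}$, the non-trivial
composition factor of the Burau representation. Each simple module $D$ carries
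an invariant Hermitian form and an invariant $\O$-lattice, and we write
$\SU(D,\O)$ for the stabilizer of the lattice in the special unitary group. Our
main result, Theorem~\ref{main}, is the following.

\smallskip
\emph{Let $D$ have depth $k\ge1$, and let $n\ge\ell k+6$. Then the image of
$B_n$ contains a subgroup of finite index in $\SU(D,\O)$, unless $k\ge2$ and
$D\cong\ext{k}R_n$. In that case the image is the $k$th exterior power of the
arithmetic group attached to $R_n$.}
\smallskip

The depth may thus be a fixed positive fraction of $n$. For partitions with two
rows, the theorem applies to Jones representations whose dimension grows
exponentially with $n$. For $k=1$ and $\ell\ge7$ it improves the bound of
\cite{V3}. It does not reach the unitary modules used in topological quantum
computing; we return to this at the end.

The proof is an induction on depth. Think of a vector in a module of depth $k$
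as a configuration of $k$ particles on $n$ strands. If the modules of smaller
depth are arithmetic, then superrigidity produces braids on the first $n-\ell$
strands that act trivially on fewer than $k$ particles, but not on $k$. Such a
braid acts only when the last $\ell$ strands are empty. Its commutator with a
loop around those $\ell$ strands is therefore unipotent, and we obtain enough
unipotent elements to generate a lattice.

Several ingredients come from earlier work. The idea of extracting unipotent
elements from the degeneration of the Burau representation on $\ell$ strands is
Venkataramana's \cite{V3}, and our arithmeticity criterion follows his methods
in \cite{V1,V2}. The eigenvalue arguments come from \cite{FLW,LRW}. Intersecting
kernels by means of commutators goes back to Long \cite{Lo}. What is new is the
use of arithmeticity in one depth to localize braids in the next.

The second section collects facts about depth. The third studies the action of
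normal subgroups and contains the appeal to superrigidity. The fourth produces
transvections and shows that they force arithmeticity. The fifth proves the main
theorem. The sixth applies the same localization to faithfulness at a generic
parameter, and ends with the cases that remain open.

\section{Modules of small depth}

Let $F$ be the maximal real subfield of $K$. Our assumption on $\ell$ gives
$F\ne\Q$, and it implies that $-\zeta$ has order at least $5$. We regard $K$ as
a subfield of $\C$. Irreducibility and Zariski closures are understood over
$\C$. For $\tau\in\Gal(K/\Q)$, we write $D^\tau$ for the Galois conjugate of a
representation $D$.

We use the following facts.
\begin{enumerate}
\item[(a)] The $D^\la$ are absolutely simple. Every composition factor $D^\nu$
of the Specht module $S^\alpha$, or of the permutation module $M^\alpha$,
satisfies $\nu\trianglerighteq\alpha$. If $\alpha$ is $\ell$-regular, then
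$D^\alpha$ occurs in $M^\alpha$, and it occurs exactly once in $S^\alpha$
\cite{DJ}.
\item[(b)] In the Grothendieck group, the restriction of $S^\alpha$ to
$H_{n-1}$ is the sum of the Specht modules obtained by removing one box from
$\alpha$. Also, $S^{(n-i,1^i)}$ equals the $i$th exterior power of the reduced
Burau representation. These are specializations of identities at a generic
parameter \cite{J2}.
\item[(c)] Suppose that $\la$ is $\ell$-regular, and that removing a box from
its first row leaves an $\ell$-regular partition $\la^-$. Then $D^{\la^-}$ is a
composition factor of the restriction of $D^\la$ to $H_{n-1}$. This is part of
the modular branching rule \cite{Br}, since a removable box in the first row is
always normal.
\item[(d)] If $n\ge5$, and $D$ is a simple module of dimension $>1$ on which
$-\zeta$ is an eigenvalue of $\sigma_1$ of multiplicity one, then $D\cong R_n$
\cite{Fo}.
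\end{enumerate}

Specht modules are unitary when the parameter is close to $1$ on the unit circle
\cite{We}. Hence their characters satisfy $\chi(g^{-1})=\overline{\chi(g)}$ on
the whole circle. By (a), the character of each simple module $D$ is an integral
combination of these. So $D^*$ is isomorphic to the complex conjugate of $D$,
and $D$ has a non-degenerate invariant Hermitian form $h$. The $\O$-span of the
image of $B_n$ in $H_n$ is finitely generated, so $D$ also has an invariant
lattice. We call $D$ \emph{full} if $h$ is isotropic over $K$ and the image of
$B_n$ contains a subgroup of finite index in $\SU(D,\O)$.

Permutation modules have a convenient model \cite{Ji}. Fix an alphabet
$\{0,1,\dots,r\}$, with $r$ at least as large as the depths under discussion,
and consider the $K$-span of the words of length $n$. Let $\sigma_i$ act on the
letters in positions $i$ and $i+1$ by
\begin{equation}\label{Rmat}
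aa\mapsto aa,\qquad ab\mapsto ba,\qquad
ba\mapsto\zeta\,ab+(1-\zeta)\,ba\qquad(a<b).
\end{equation}
Let $M_{n,k}$ be the span of the words with exactly $k$ non-zero letters. It is
a sum of permutation modules. By (a), its composition factors have depth at most
$k$, and every simple module of depth $k$ is among them. As a representation of
$B_j\times B_{n-j}$,
\begin{equation}\label{split}
M_{n,k}=\bigoplus_{i\le k}M_{j,i}\otimes M_{n-j,k-i}.
\end{equation}

\begin{lemma}\label{count}
Let $D$ be a simple module of depth at most $k$. On any common eigenvector of
$\sigma_1,\sigma_3,\sigma_5,\dots$ in $D$, at most $k$ of these generators have
eigenvalue $-\zeta$.
\end{lemma}

\begin{proof}
The operator $\sigma_i-1$ kills every word with $00$ in positions $i$ and $i+1$.
So the product of any $k+1$ of $\sigma_1-1,\sigma_3-1,\dots$ vanishes on
$M_{n,k'}$ for all $k'\le k$.
\end{proof}

In particular, a simple module of depth $k\ge1$ has dimension $>1$ as soon as
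$n\ge2k+2$.

\begin{lemma}\label{branch}
Let $\la=(n-k,\mu)$ be $\ell$-regular, and let $2k<j\le n$. The composition
factors of the restriction of $D^\la$ to $H_j$ have depth at most $k$, and
$D^{(j-k,\mu)}$ occurs exactly once.
\end{lemma}

\begin{proof}
The first claim follows from (\ref{split}). By (c), the module $D^{(j-k,\mu)}$
occurs. By (b), the restriction of $S^\la$ is a sum of modules $S^\nu$ with
$\nu\subset\la$. If $S^\nu$ contains $D^{(j-k,\mu)}$, then $\nu_1\le j-k$ by
(a), which forces $\nu=(j-k,\mu)$. This $\nu$ occurs once, because $\la/\nu$ is
a single row. Now apply (a) again.
\end{proof}

\begin{lemma}\label{infinite}
Let $n\ge5$, and let $D$ be a simple module of dimension $>1$. Then
$\dim D\ge3$, and the image of $B_n$ in $\PGL(D)$ is infinite.
\end{lemma}

\begin{proof}
The algebra $H_4$ is semisimple, and $\sigma_1=\sigma_3$ on its simple modules
of dimensions $1$ and $2$. If $\sigma_1=\sigma_3$ on $D$, then $\sigma_4$
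commutes with $\sigma_3$, and the braid relations make all the generators equal.
This is impossible. So $D$ contains one of the two three-dimensional
$H_4$-modules, which are $R_4$ and $\ext{2}R_4$.

Both have infinite projective image \cite{J1,FLW}. Indeed, the invariant form on
$R_4$ is indefinite at each embedding of $K$ with $\mathrm{Re}\,\zeta<0$. Such
an embedding exists for our values of $\ell$.
\end{proof}

\section{Normal subgroups}

The braid group is generated by the conjugates of $\sigma_1$, and $\sigma_1$ has
two eigenvalues whose ratio is not $-1$. This severely restricts the action of
normal subgroups. The first lemma is a case of \cite[Lemmas 2.1 and 2.2]{LRW}.
Throughout this section, $n\ge5$.

\begin{lemma}\label{clifford}
Let $D$ be a simple module. If $D\otimes\C$ is a tensor product of projective
representations of $B_n$, then all but at most one of the factors have dimension
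one. Every normal subgroup of $B_n$ acts on $D$ either by scalars or
irreducibly.
\end{lemma}

\begin{proof}
If $\sigma_1$ were non-scalar on two factors, it would have at least three
eigenvalues, or two with ratio $-1$. So it is scalar on all but at most one
factor. The same then holds for $B_n$, and those factors have dimension one by
irreducibility.

Let $N$ be a normal subgroup. If $\sigma_1$ permuted the $N$-isotypic components
non-trivially, its spectrum would contain a coset of a non-trivial finite
subgroup of $\C^\times$, which it does not. So $B_n$ preserves each component,
and there is only one. By Clifford theory, $D\otimes\C=D_1\otimes D_2$
projectively, with $N$ irreducible on $D_1$ and scalar on $D_2$. The first
assertion finishes the proof.
\end{proof}

\begin{lemma}\label{comm}
If two normal subgroups $N_1,N_2$ of $B_n$ are both non-scalar on a simple
module $D$, then so is $[N_1,N_2]$.
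\end{lemma}

\begin{proof}
Suppose not, and let $d=\dim D$. For $g\in N_2$ and $x\in N_1$, the commutator
$[g,x]$ acts as a $d$th root of unity. Thus $g^d$ commutes with $N_1$ on $D$,
and so it is scalar. By Burnside's theorem on linear groups of finite exponent,
the image of $N_2$ in $\PGL(D)$ is finite. It is also irreducible, so its
centralizer and its normalizer in $\PGL(D)$ are finite. This contradicts
Lemma~\ref{infinite}.
\end{proof}

\begin{lemma}\label{twist}
Let $n\ge4k+2$, let $D$ and $D'$ be simple modules of depth at most $k$ and
dimension $>1$, and let $\tau\in\Gal(K/\Q)$. Assume one of the following.
\begin{enumerate}
\item $D'\cong\chi\otimes D^\tau$ for some character $\chi$ of $B_n$.
\item $D'$ and $D^\tau$ are isomorphic as representations of a normal subgroup
which is non-scalar on $D$.
\end{enumerate}
Then $\tau=1$ and $D'\cong D$. In particular, $D'$ is never isomorphic to
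$\chi\otimes D^*$.
\end{lemma}

\begin{proof}
By Lemma~\ref{clifford} and Schur's lemma, (2) implies (1). In case (1) we have
$$\{1,-\zeta\}=\chi(\sigma_1)\cdot\{1,-\tau\zeta\}.$$
So either $\tau=1$ and $\chi=1$, or $\tau$ is complex conjugation and
$\chi(\sigma_1)=-\zeta$. In the second case, passing from $D$ to $D'$ exchanges
the two eigenvalues of each generator. Take a common eigenvector in $D$ of the
$2k+1$ generators $\sigma_1,\sigma_3,\dots,\sigma_{4k+1}$.
Lemma~\ref{count}, applied to $D$ and to $D'$, shows that each of the two
eigenvalues occurs at most $k$ times. This is absurd.
\end{proof}

We need Margulis superrigidity \cite[Ch.~VIII]{Ma} in the following form. Let
$G$ be a simply connected, absolutely almost simple $F$-group whose ranks at the
real places $v$ of $F$ add up to at least $2$. Then every finite-dimensional
complex representation of an arithmetic subgroup of $G$ agrees, on a subgroup of
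finite index, with an algebraic representation of $\prod_vG\times_{F,v}\C$.

\begin{prop}\label{rigid}
Let $n\ge4k+2$, and let $D$ and $E$ be simple modules of depth at most $k$ and
dimension $>1$, with $D$ full. Suppose that every braid which is scalar on $D$
is scalar on $E$. Then either $E\cong D$, or $E$ is an exterior power of $R_n$.
\end{prop}

\begin{proof}
Let $d=\dim D$. Choose a normal subgroup $B'$ of finite index in $B_n$ whose
images in $\GL(D)$ and $\GL(E)$ are torsion-free and of determinant one. These
images contain no non-trivial scalars. So the action of $B'$ on $E$ factors
through its image in $\SU(D,\O)$, which has finite index.

Since $h$ is isotropic and $F\ne\Q$, superrigidity applies. After shrinking
$B'$, its action on $E$ comes from an algebraic representation $\psi$ of
$\prod_\tau\SL(D^\tau\otimes\C)$, where $\tau$ runs over $\Gal(K/\Q)$ modulo
complex conjugation. By Lemmas \ref{infinite} and~\ref{clifford}, $B'$ is
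irreducible on $E$. Hence $\psi$ is a tensor product of irreducible
representations $\psi_\tau$.

A braid $g\in B_n$ now acts projectively on $E$ in two ways, directly and
through $\psi$. Both induce the same automorphism of the image of $B'$, so they
agree. By Lemma~\ref{clifford}, only one $\psi_\tau$ is non-trivial.

Some root $\alpha$ of $\SL_d$ takes the value $-\tau\zeta$ on the image of
$\sigma_1$. Three consecutive weights in an $\alpha$-string would give three
distinct eigenvalues of $\sigma_1$ on $E$. All roots are conjugate, so
$\psi_\tau$ is minuscule (compare \cite[Prop.~2.4]{LRW}). That is,
$\psi_\tau=\ext{i}$ with $1\le i\le d-1$. Comparing ratios of eigenvalues shows
that $\tau$ is trivial or is complex conjugation. Replacing $i$ by $d-i$ in the
second case, we obtain
$$E\cong\chi\otimes\ext{i}D$$
for some character $\chi$.

By Lemma~\ref{twist}, $i\ne d-1$, and $i=1$ gives $E\cong D$. Suppose
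$2\le i\le d-2$. If both eigenvalues of $\sigma_1$ on $D$ had multiplicity at
least two, there would be at least three eigenvalues on $E$. If $1$ had
multiplicity one, then (d) would make a twist of $D^*$ isomorphic to $R_n$,
contrary to Lemma~\ref{twist}. So $-\zeta$ has multiplicity one, and
$D\cong R_n$ by (d). The eigenvalues of $\sigma_1$ on $\ext{i}R_n$ are $1$ and
$-\zeta$, so $\chi=1$.
\end{proof}

\section{Transvections}

In this section, $(V,h)$ is a non-degenerate Hermitian space over $K$ of
dimension at least $3$, and $\Gamma$ is a group of isometries preserving an
$\O$-lattice. The form is linear in its first variable, and $\dagger$ denotes
the adjoint. Put $K^-=\{c\in K:\bar c=-c\}$. For a non-zero isotropic vector $y$
and $c\in K^-$, the \emph{transvection}
$$T_{y,c}(x)=x+c\,h(x,y)\,y$$
is an isometry. We say that $\Gamma$ is \emph{rich at $y$} if the additive group
$\{c:T_{y,c}\in\Gamma\}$ spans $K^-$ over $\Q$.

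\begin{lemma}\label{make}
Let $\Lambda$ be a subgroup of $\Gamma$, and let $J\subset\End_K(V)$ be the
$\Q$-span of the operators $\beta-1$ for $\beta\in\Lambda$. Let
$\gamma\in\Gamma$ satisfy
$$J(\gamma-1)J=0.$$
Suppose that $J$ contains $Kf$, where $f$ is the orthogonal projection onto a
non-degenerate line $Ks$, and that $y=(\gamma-1)s$ is non-zero. Then $y$ is
isotropic and $\Gamma$ is rich at $y$.
\end{lemma}

\begin{proof}
Put $\nu=\gamma-1$, $S=JV$ and $Y=\nu S$. The algebra $J$ is stable under
$\dagger$, so $S^\perp$ is the common kernel of its elements. The hypothesis and
its adjoint say that $\nu S$ and $\nu^\dagger S$ lie in $S^\perp$. Since
$\nu^\dagger\nu=-\nu-\nu^\dagger$, the subspace $Y$ is totally isotropic. In
particular, $y$ is isotropic.

Let $U$ be the group of isometries acting trivially on $Y$ and on $Y^\perp/Y$.
They also act trivially on $V/Y^\perp$. The map $A(u)=(u-1)|_{Y^\perp}$ is a
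homomorphism from $U$ to $\mathrm{Hom}(Y^\perp/Y,Y)$.

Let $\beta\in\Lambda$. It fixes $Y$ pointwise, so it preserves $Y^\perp$. For
$x\in Y^\perp$ we have $\nu^\dagger x\in S^\perp$, and hence
$(\beta-1)\gamma^{-1}x=(\beta-1)x$. This gives
$\gamma\beta\gamma^{-1}x=\beta x+\nu(\beta-1)x$. Replacing $x$ by $\beta^{-1}x$,
we find
$$\gamma\beta\gamma^{-1}\beta^{-1}x=x+\nu(1-\beta^{-1})x\qquad(x\in Y^\perp).$$
So this commutator lies in $\Gamma\cap U$. It follows that for each $a\in J$
there are an integer $m\ge1$ and an element $u\in\Gamma\cap U$ with
$A(u)=m\nu a|_{Y^\perp}$.

Now take $u=1+X$ and $u'=1+X'$ in $U$, with $A(u)=\nu a$ and $A(u')=\nu a'$ on
$Y^\perp$, where $a,a'\in J$. For $x\in V$ and $x'\in Y^\perp$,
$$h(X'x,x')=h\bigl(x,(u'^{-1}-1)x'\bigr)=-h(x,\nu a'x').$$
Thus $X'x\equiv-a'^\dagger\nu^\dagger x$ modulo $Y$, and similarly for $X$. Any
product of three of the operators $X,X'$ vanishes, so
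$$[u,u']=1+XX'-X'X=1-\nu\,(aa'^\dagger-a'a^\dagger)\,\nu^\dagger.$$
Take $a=mcf$ and $a'=m'f$, with $c\in K$ and suitable positive integers $m,m'$.
The commutator is then the transvection along $y$ with parameter
$-mm'(c-\bar c)/h(s,s)$. As $c$ varies, these parameters span $K^-$.
\end{proof}

The next proposition is a variant of the criteria in \cite{V1,V2}. It rests on
two theorems.

First, if $I$ is a non-zero ideal in the ring of integers $\O_F$ of $F$, then
the upper and lower elementary matrices with entry in $I$ generate a subgroup of
finite index in $\SL_2(\O_F)$ \cite{Va,Li}. This uses $F\ne\Q$.

Second, let $G$ be a semisimple real algebraic group of real rank at least $2$.
A discrete Zariski-dense subgroup of $G$ that contains an irreducible lattice of
a non-trivial horospherical subgroup is a lattice in $G$
\cite[Theorem~1.1]{BM}. The case we need goes back to Raghunathan \cite{Ra} and
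Venkataramana \cite{V2}.

\begin{prop}\label{criterion}
Suppose that $\Gamma$ is rich at some isotropic vector $y$, and that its Zariski
closure contains $\SL(V\otimes\C)$. Then $\Gamma$ contains a subgroup of finite
index in $\SU(V,\O)$.
\end{prop}

\begin{proof}
Let $G=\SU(V)$, regarded as an $F$-group. The group $\Gamma_1=\Gamma\cap G(F)$
contains $[\Gamma,\Gamma]$, so it is Zariski-dense in $G$. Also, $\Gamma$ is
rich at every vector of $\Gamma y$.

Let $y'\in\Gamma y$ with $h(y,y')\ne0$. The special unitary group of the plane
$P=Ky+Ky'$ is isomorphic to $\SL_2(F)$, and the transvections along $y$ and $y'$
are its elementary matrices. By the first theorem quoted above, for every
$\epsilon$ in some subgroup of finite index in $\O_F^\times$, the group
$\Gamma_1$ contains the element
$$t(y',\epsilon)\colon\quad y\mapsto\epsilon y,\qquad
y'\mapsto\epsilon^{-1}y',\qquad x\mapsto x\quad(x\in P^\perp).$$

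Fix one such $y'$, and let $U_y$ be the unipotent radical of the stabilizer of
$Ky$ in $G$. The group $U_y(F)$ acts simply transitively on the isotropic lines
not orthogonal to $y$. The formula $\pi(u)=uy'-y'$ defines a surjective
homomorphism $\pi\colon U_y(F)\to y^\perp/Ky$, whose kernel is the group of
transvections along $y$. Conjugation by $t(y',\epsilon)$ multiplies $\pi$ by
$\epsilon$.

Let $W$ be the $\Q$-span of $\pi(\Gamma_1\cap U_y)$. A subgroup of finite index
in $\O_F^\times$ generates the field $F$, because proper subfields have smaller
unit rank. So $W$ is an $F$-subspace.

Let $g\in\Gamma_1$ with $h(gy,y)\ne0$, and let $u_g\in U_y(F)$ carry $Ky'$ to
$Kgy$. For a suitable $\epsilon\ne1$, the group $\Gamma_1$ contains both
$t=t(y',\epsilon)$ and $t(gy,\epsilon)=u_gtu_g^{-1}$. Since
$$\pi(u_gtu_g^{-1}t^{-1})=(1-\epsilon)\,\pi(u_g),$$
we have $\pi(u_g)\in W$. The assignment $g\mapsto\pi(u_g)$ is a dominant
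$F$-rational map from $G$ to the $F$-vector space $y^\perp/Ky$. By Zariski
density, $W=y^\perp/Ky$.

Together with richness, this shows that $\Gamma_1$ contains a subgroup of finite
index in the group of integral points of $U_y$. By conjugation, the same holds
for $U_{y'}$.

Finally, embed $\Gamma_1$ in $G_\infty=\prod_vG(F_v)$, the product over the real
places. Every factor is non-compact, so the real rank is at least $2$. The
subgroup $\Gamma_1$ is discrete. It contains lattices in two opposite
horospherical subgroups, and these lattices are irreducible because they inject
into each factor. The two horospherical subgroups generate $G_\infty$, so
$\Gamma_1$ is Zariski-dense. By the second theorem, $\Gamma_1$ is a lattice. It
therefore has finite index in the lattice $\SU(V,\O)$.
\end{proof}

\section{The arithmeticity theorem}

We first identify the exterior powers of the Burau module, which have to be set
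aside in the induction.

\begin{lemma}\label{hooks}
Let $k\ge2$ and $4k+2\le j\le n$, and assume that $R_j$ and $R_n$ are full. Let
$(n-k,\mu)$ be $\ell$-regular. If $D^{(j-k,\mu)}$ is an exterior power of $R_j$,
then $D^{(n-k,\mu)}\cong\ext{k}R_n$.
\end{lemma}

\begin{proof}
Let $m$ be $j$ or $n$. Fullness implies that the non-zero modules $\ext{i}R_m$
are simple. By (a) and (b), $\ext{i}R_m$ has depth at most $i$.

Suppose $a\le i$ and $2a\le m$. The $(-\zeta)$-eigenvectors of
$\sigma_1,\sigma_3,\dots,\sigma_{2a-1}$ in $R_m$ span a complement to the common
fixed space of these generators. Wedge them with $i-a$ independent fixed
vectors. The result is a vector of $\ext{i}R_m$ on which all $a$ generators act
by $-\zeta$. So the depth is at least $a$, by Lemma~\ref{count}. Hence
$\ext{i}R_m$ has depth $k$ if and only if $i=k$.

Write $\ext{k}R_n=D^{(n-k,\mu_0)}$. The restriction of $R_n$ to $H_j$ has
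composition factors $R_j$, once, and the trivial module. So the composition
factors of the restriction of $\ext{k}R_n$ are among the $\ext{i}R_j$ with
$i\le k$. By Lemma~\ref{branch}, $D^{(j-k,\mu_0)}\cong\ext{k}R_j$. The
hypothesis now gives $\mu=\mu_0$.
\end{proof}

\begin{thm}\label{main}
Let $\ell\ge5$, $\ell\ne6$, and let $D$ be a simple $H_n$-module of depth
$k\ge1$, where $n\ge\ell k+6$. Then one of the following holds.
\begin{enumerate}
\item The Hermitian form on $D$ is isotropic, and the image of $B_n$ contains a
subgroup of finite index in $\SU(D,\O)$.
\item $k\ge2$ and $D\cong\ext{k}R_n$, where $R_n$ satisfies \textup{(1)}.
\end{enumerate}
\end{thm}

\begin{proof}
We use induction on $k$. Write $D=D^{(n-k,\mu)}$, and assume that we are not in
case (2). Put
$$j=n-\ell,\qquad E=D^{(j-k,\mu)}.$$
Then $j\ge\ell(k-1)+6\ge4k+2$. The induction hypothesis applies to all
$H_j$-modules of positive depth less than $k$. If $k\ge2$, it shows that $R_j$
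and $R_n$ are full, so $E$ is not an exterior power of $R_j$, by
Lemma~\ref{hooks}. We regard $B_j$ as the subgroup of $B_n$ on the first $j$
strands.

\smallskip
\emph{Step 1: braids that act trivially on fewer than $k$ particles.}
For a simple $H_j$-module $D'$ of depth less than $k$, let $N(D')$ be the normal
subgroup of $B_j$ that acts on $D'$ by scalars. We claim that $N(D')$ is
non-scalar on $E$. This is clear if $D'$ is trivial. If $D'$ is full, it follows
from Proposition~\ref{rigid}. Otherwise $D'$ is an exterior power of $R_j$, and
$N(D')$ contains $N(R_j)$.

By Lemma~\ref{comm}, the intersection $N$ of all the groups $N(D')$ is
non-scalar on $E$. So is every term of its derived series. On
$\bigoplus_{i<k}M_{j,i}$, the group $N$ acts by triangular matrices, so some
term $\Lambda_0$ of the derived series acts trivially there. Put
$\Lambda=[\Lambda_0,\Lambda_0]$. This is a normal subgroup of $B_j$, and it has
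three properties:
\begin{enumerate}
\item[(i)] it acts trivially on $M_{j,i}$ for all $i<k$;
\item[(ii)] it acts irreducibly on $E$;
\item[(iii)] it acts trivially on every simple $H_j$-module on which it acts by
scalars.
\end{enumerate}
Property (iii) holds because $\Lambda_0$ is scalar on any such module, by
Lemma~\ref{comm}. Let $J$ be the augmentation ideal of $\Q\Lambda$.

\smallskip
\emph{Step 2: a loop around the empty strands.}
Let $M^0\subset M_{n,k}$ be the span of the words whose last $\ell$ letters are
all $0$. By (i) and (\ref{split}), $J$ kills all other words, and it maps
$M_{n,k}$ into $M^0$. Put
$$\gamma=\sigma_j^{-1}\sigma_{j+1}^{-1}\cdots\sigma_{n-1}^{-1}\,
\sigma_{n-1}^{-1}\cdots\sigma_{j+1}^{-1}\sigma_j^{-1}.$$

Let $w_0$ be a word in $M^0$. If its $j$th letter is $0$, then it is fixed by
$\sigma_j$ and by $\gamma$. Otherwise, let $w_i$ be the word obtained by moving
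that letter to position $j+i$. For $1\le i\le\ell$, formula (\ref{Rmat}) gives
$$\sigma_{j+i-1}^{-1}w_{i-1}=w_i,\qquad
\sigma_{j+i-1}^{-1}w_i=\zeta^{-1}w_{i-1}+(1-\zeta^{-1})w_i,$$
and $\sigma_{j+i-1}$ fixes the other words $w_{i'}$. The right half of $\gamma$
therefore sends $w_0$ to $w_\ell$. Applying the left half and using
$\zeta^\ell=1$, we get
$$(\gamma-1)w_0=(1-\zeta^{-1})\sum_{i=1}^{\ell}\zeta^iw_i.$$
The right side is killed by $J$. Applying $\sigma_j-1$ to it gives
$(1-\zeta^{-1})\zeta(w_0-w_1)$, while $(\sigma_j-1)w_0=\zeta(w_1-w_0)$.

So the following identities hold on $M_{n,k}$ for all $a,a'\in J$, and hence on
its subquotient $D$:
\begin{align}
a'(\gamma-1)a&=0,\label{e1}\\
(\sigma_j-1)(\gamma-1)a&=(\zeta^{-1}-1)(\sigma_j-1)a,\label{e2}\\
(\sigma_i-1)a&=0\qquad(j<i<n).\label{e3}
\end{align}

\smallskip
\emph{Step 3: a projection of rank one.}
Let $E_1=E,E_2,\dots,E_b$ be the distinct composition factors of $D|_{H_j}$ on
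which $\Lambda$ is non-trivial. They have depth at most $k$, and $E$ has
multiplicity one, by Lemma~\ref{branch}. By (iii) and
Lemmas \ref{clifford} and~\ref{twist}, the conjugates $E_i^\tau$, for
$1\le i\le b$ and $\tau\in\Gal(K/\Q)$, are pairwise non-isomorphic non-trivial
irreducible representations of $\Lambda$. By the density theorem, $J\otimes\C$
maps onto the product of their endomorphism algebras. Comparing dimensions, we
see that
$$J\longrightarrow\prod_{i=1}^b\End_K(E_i)$$
is surjective.

Choose $x\in J$ acting on $E$ as the orthogonal projection $p$ onto a
non-degenerate line, and as zero on the other $E_i$. The anti-automorphism
$\dagger$ of $\Q\Lambda$ given by $\beta\mapsto\beta^{-1}$ induces the adjoint
on $D$ and on each $E_i$. Replacing $x$ by $(x+x^\dagger)/2$, we may assume
$x=x^\dagger$.

On $D$, the operator $x$ has the eigenvalue $1$ with algebraic multiplicity one,
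and its other eigenvalues are $0$. So $f=x^{\dim D}$ acts on $D$ as the
orthogonal projection onto a non-degenerate line $Ks$. For $c\in K$, choose
$x_c\in J$ acting as $cp$ on $E$ and as zero on the other $E_i$. Then $fx_cf$
acts on $D$ as a multiple of $f$, and its trace is $c$. Hence the image of $J$
in $\End_K(D)$ contains $Kf$.

Since $\Lambda$ is normal in $B_j$, we may replace $f$ and $s$ by $gfg^{-1}$ and
$gs$ for any $g\in B_j$. Suppose that $(\gamma-1)gs=0$ for all such $g$. Each
$gs$ lies in $JD$, so by (\ref{e2}) and (\ref{e3}) it is fixed by
$\sigma_j,\dots,\sigma_{n-1}$. The span of these vectors is then stable under
$B_n$, and so it equals $D$. Thus $\sigma_j$ acts trivially on $D$, which is
impossible since $k\ge1$. We may therefore assume that $y=(\gamma-1)s$ is
non-zero.

\smallskip
\emph{Step 4: conclusion.}
By (\ref{e1}) and Lemma~\ref{make}, the vector $y$ is isotropic and the image
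$\Gamma$ of $B_n$ is rich at $y$.

The identity component of the Zariski closure of $\Gamma$ is irreducible, by
Lemmas \ref{infinite} and~\ref{clifford}. So the derived algebra of its Lie
algebra is semisimple and irreducible, and it is normalized by a transvection.
Such a Lie algebra is the full special linear or symplectic algebra
\cite[Theorem~1.5]{Ka}. In the symplectic case, $\Gamma$ would preserve a
bilinear form up to scalars, so that $D\cong\chi\otimes D^*$. This is excluded
by Lemma~\ref{twist}. Hence the closure contains $\SL(D\otimes\C)$, and
Proposition~\ref{criterion} gives (1).
\end{proof}

\begin{cor}
Let $1\le k\le(n-6)/\ell$, and let $D$ be the simple Temperley--Lieb module
$D^{(n-k,k)}$ with $n-2k$ through strands. Then the image of $B_n$ is
commensurable with $\SU(D,\O)$. This group is a non-uniform irreducible lattice
in a semisimple Lie group of real rank at least $2$.
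\end{cor}

\begin{proof}
For $k\ge2$, the module $\ext{k}R_n$ contains a non-zero vector on which both
$\sigma_1$ and $\sigma_2$ act by $-\zeta$. The Temperley--Lieb relation forbids
this, so case (2) of the theorem does not occur. The determinants of braids form
a finite group, and the claim follows from case (1).
\end{proof}

A diagram with $k$ adjacent cups has non-zero norm in this module. It follows
that every choice of $k$ generators among $\sigma_1,\sigma_3,\dots$ has a common
$(-\zeta)$-eigenvector. By Lemma~\ref{count}, these vectors are independent, so
$\dim D\ge\binom{\lfloor n/2\rfloor}{k}$. For $k=\lfloor(n-6)/\ell\rfloor$, this
grows exponentially with $n$.

\section{Application to faithfulness}

\subsection{Generic parameter}
Now replace $\zeta$ by an indeterminate $t$. The Hecke algebra over $\Q(t)$ is
semisimple, and $S^\la$ is a summand of $M_{n,k}$ for $k=n-\la_1$. Bigelow
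\cite{Bi} proved that the Burau representation of $B_5$ is not faithful.
Localization carries his result to every depth.

\begin{thm}\label{unfaithful}
Let $k\ge1$ and $n\ge4k+1$. There is a non-central braid in $B_n$ that acts
trivially on all the generic representations $S^\la$ with $\la_1\ge n-k$. In
particular, $S^{(n-2,2)}$ is unfaithful for $n\ge9$.
\end{thm}

\begin{proof}
Let $N_k$ be the kernel of the action of $B_{4k+1}$ on
$\bigoplus_{i\le k}M_{4k+1,i}$. Taking determinants on the Burau representation
shows that its elements have exponent sum zero, so its non-trivial elements are
non-central. By (\ref{split}), it is enough to prove that $N_k\ne1$. For $k=1$
this is Bigelow's theorem.

Assume that $N_k\ne1$. In $B_{4k+5}$, let $x\in N_k$ act on the strands
$1,\dots,4k+1$, and let $x'\in N_1$ act on the strands $4k+1,\dots,4k+5$. For
$i\le k+1$, write $M_{4k+5,i}=M'\oplus M''$, where $M'$ is spanned by the words
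ending in $0000$ and $M''$ by the remaining words.

The braid $x$ preserves $M'$. It is trivial on $M''$, because those words have
at most $k$ non-zero letters in the first $4k+1$ positions. The braid $x'$ fixes
every word with at most one non-zero letter in the last five positions, so it is
trivial on $M'$. It preserves the span of the words with at least two non-zero
letters in those positions, and that span lies in $M''$. So $x'$ preserves
$M''$. Hence the actions of $x$ and $x'$ commute, and $[x,x']\in N_{k+1}$.

A non-central normal subgroup of a braid group on at least five strands contains
a pseudo-Anosov element \cite{Lo,Iv}. Choose $x$ and $x'$ to be pseudo-Anosov on
their respective discs. The canonical reduction system of $x$ in $B_{4k+5}$ is
the curve around the first $4k+1$ punctures, so any braid commuting with $x$
preserves this curve. But the curve crosses the disc of $x'$ essentially, so
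$x'$ moves it. Therefore $[x,x']\ne1$.
\end{proof}

\subsection{Concluding remarks}
Theorem~\ref{main} does not settle the arithmeticity problem for all simple
modules. Some restriction is necessary, as the thin images of $B_3$ show, but we
do not claim that the bound $n\ge\ell k+6$ is sharp. We have not treated
$\ell\in\{2,3,4,6\}$, where $F=\Q$ and the proof of
Proposition~\ref{criterion} lacks units. Nor have we treated the BMW
representations of \cite{LRW}.

The most important remaining case is that of the unitary modules studied in
\cite{FLW}. Their Hermitian forms are definite at one place, so their images
contain no non-trivial unipotent elements, and our method cannot apply. For
large $n$, we do not know whether those images are arithmetic or thin.
Similarly, Theorem~\ref{unfaithful} reaches depth about $n/4$, while the full
Temperley--Lieb representation involves all depths up to $n/2$. It therefore
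says nothing about the faithfulness of that representation.

\end{document}
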